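# The charges of $\mathrm G_2$-instantons on generalised Kummer constructions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study which classes in $H^4$ are charges of $\mathrm G_2$-instantons on Joyce's resolutions of flat orbifolds $T^7/\Gamma$, close to the orbifold limit. Under hypotheses satisfied by Joyce's first example, the answer for classes pulled back from the orbifold is given, up to multiples and boundary cases, by the Chern–Weil inequalities. Moreover, the charges generate a cone with non-empty interior in all of $H^4$, so bundles carrying $\mathrm G_2$-instantons generate rational K-theory. The connections that we glue are all obstructed, and solutions are found by Morse theory.

## 1 Introduction

The proposal of Donaldson–Thomas [DT] to count $\mathrm G_2$-instantons raises a prior question: which bundles carry any? On a projective manifold the Donaldson–Uhlenbeck–Yau theorem turns the corresponding question into algebraic geometry. Nothing of this kind is available for holonomy $\mathrm G_2$.

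Walpuski [W] constructed $\mathrm G_2$-instantons on Joyce's generalised Kummer constructions [J1, J2] from acyclic flat connections on the orbifold. His method was extended by Platt [Pl] and Gutwein [G], and there are constructions on twisted connected sums [SW, MNS]. All of these start from building blocks satisfying a non-degeneracy condition, and the examples obtained have rather special charges. On Joyce's first manifold, for instance, $H^4$ has dimension $43$, while the charges obtainable from [W] lie in a subspace of dimension $3$. In this article we prove an existence theorem whose only condition on the charge is numerical.

Let $Y_0=T^7/\Gamma$ be a flat $\mathrm G_2$-orbifold with $3$-form $\phi_0$ and $4$-form $\psi_0$ which is *admissible* in the sense of [W]. Thus each component $S_j$ of the singular set has a neighbourhood modelled on $(T^3\times\mathbb C^2/G_j)/H_j$, with $G_j\subset \mathrm{SU}(2)$ and $H_j$ acting freely on $T^3$. A choice of $H_j$-equivariant ALE spaces $X_j$ gives a resolution $\varpi\colon Y\to Y_0$ and torsion-free $\mathrm G_2$-structures $\phi_t$ on $Y$, for small $t>0$. Put $\psi_t:=*\phi_t$. A *$\mathrm G_2$-instanton* on a Hermitian bundle $E$ is a unitary connection with $F_A\wedge\psi_t=0$. Its *charge* is $\kappa(E):=-\mathrm{ch}_2(E)$, which equals $c_2(E)$ for $\mathrm{SU}(r)$-bundles.

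A class $\kappa\in H^4(Y,\mathbb R)$ has a *bulk part* $\kappa_0\in H^4(Y_0,\mathbb R)=(\Lambda^4\mathbb R^7)^\Gamma$, defined by
$$\int_{Y_0}\kappa_0\wedge\beta=\langle\kappa\cup\varpi^*\beta,[Y]\rangle\qquad\text{for all }\beta\in H^3(Y_0,\mathbb R).$$
Let $\mathfrak g:=\{\omega\in\Lambda^2\mathbb R^7:\omega\wedge\psi_0=0\}\cong\mathfrak g_2$. The *Chern–Weil cone* $\mathcal C\subset H^4(Y_0,\mathbb R)$ is the closed convex cone generated by the forms
$$-\sum_{\gamma\in\Gamma}\gamma\omega\wedge\gamma\omega,\qquad\omega\in\mathfrak g .$$

We make the following assumptions.

* **(A)** $b_1(Y_0)=0$. This holds whenever $\phi_t$ has holonomy $\mathrm G_2$.
* **(B)** $\psi_0$ is proportional to a rational form. This holds for the standard structure on $\mathbb R^7/\mathbb Z^7$, and for a dense set of $\Gamma$-invariant flat structures.
* **(C)** The resolution is *McKay equivariant* (Definition 2.1). This is automatic if all $H_j$ are trivial.

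**Theorem 1.1.** *Assume (A), (B) and (C).*

1. *The cone $\mathcal C$ has non-empty interior, and there is an open convex cone $\mathcal O\subset H^4(Y,\mathbb R)$ containing $\varpi^*(\operatorname{int}\mathcal C)$ with the following property. For each compact $K\subset\mathcal O$ there is a $T>0$ such that, for all $t<T$, every rational class in the cone over $K$ has a positive multiple which is the second Chern class of an $\mathrm{SU}(r)$-bundle carrying a $\mathrm G_2$-instanton over $(Y,\phi_t)$.*
2. *Conversely, if $E$ carries a $\mathrm G_2$-instanton over $(Y,\phi_t)$ for a sequence $t\to0$, then $\kappa(E)_0\in\mathcal C$.*

**Corollary 1.2.** *For all small $t$, the charges of irreducible $\mathrm G_2$-instantons over $(Y,\phi_t)$ span $H^4(Y,\mathbb Q)$. The bundles carrying $\mathrm G_2$-instantons generate a subgroup of finite index in $K^0(Y)$.*

The corollary is the analogue for $(Y,\phi_t)$ of the Hodge conjecture in its formulation by Chern characters. Harvey–Lawson [HL] ask a related question for calibrated cycles. To our knowledge the corollary has not previously been established for any compact manifold with holonomy $\mathrm G_2$.

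**Remark 1.3.** Theorem 1.1 is an asymptotic statement. We do not control the multiple, the rank or $T$, and the instanton realising a given class may be a direct sum. The two parts match for classes pulled back from $Y_0$, but we do not determine how far $\mathcal O$ extends in the remaining directions. The existence problem on an arbitrary $\mathrm G_2$-manifold remains open.

Line bundles on $T^7$ with constant curvature in $\mathfrak g$ are $\mathrm G_2$-instantons, and their push-forwards to $Y_0$ have the charges that generate $\mathcal C$. The gluing theorems of [W, Pl] do not apply to them. They move in families, obtained by twisting with flat line bundles, and along each family the linearised operator acquires further kernel on a periodic arrangement of hyperplanes.

Our method is to use these hyperplanes. We add auxiliary line bundles, of negligible total charge, so that the arrangement has a compact cell with every wall cooriented inwards. We call such a cell a *cage*. A cage forces a critical point of the Chern–Simons functional after any small perturbation, and in particular after resolving the orbifold.

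The linear analysis on the resolution is that of [W], and the ALE instantons are those of Kronheimer–Nakajima [KN]. The persistence argument uses Conley's index pairs [C]. The construction of cages is modelled on the rigidity theory of tensegrity frameworks [RW]. Part (2) of the theorem uses the taming forms of Donaldson–Segal [DS].

The article is organised as follows. Section 2 fixes notation and recalls what we need from [W]. Section 3 describes the orbifold instantons and defines cages, which are constructed in Section 4. Section 5 contains a finite-dimensional persistence lemma, and Section 6 the gluing theorem. Theorem 1.1 is proved in Section 7, and Section 8 gives an example. An algebraic lemma is deferred to the Appendix.

## 2 Review of $\mathrm G_2$-geometry and the Kummer construction

We identify vectors and covectors using the metric. Let $\Pi$ be the crystallographic group with $Y_0=\mathbb R^7/\Pi$. After a change of basis we may assume that $\mathbb Z^7$ is its full translation subgroup, so that $\Gamma=\Pi/\mathbb Z^7\subset\mathrm G_2$.

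By (A), $\Gamma$ fixes no non-zero vector. Hence $(\Lambda^2)^\Gamma\subset\mathfrak g$. By (B), the stabiliser of $\psi_0$ is defined over $\mathbb Q$. Hence $\mathfrak g$ is a rational subspace, and $\phi_0$ and the metric are proportional to rational tensors. We write $\mathfrak g^\circ\subset\mathfrak g$ for the set where $\Gamma$ acts freely. It is open, dense and connected, because fixed subspaces have even codimension.

For $y\in\mathbb R^7$ and $\delta\in\mathfrak g$ put
$$\ell(y,\delta):=\tfrac16\int_{T^7}y\wedge\delta^3 .$$
Each $\delta\in\mathfrak g$ kills a unit vector $v$. On $v^\perp\cong\mathbb C^3$ it is diagonal, with eigenvalues $\theta_1+\theta_2+\theta_3=0$, and $\delta^3=6\theta_1\theta_2\theta_3\,{*v}$. Permuting the eigenvalues cyclically gives $\delta_1=\delta,\delta_2,\delta_3\in\mathfrak g$ with
$$\delta_1+\delta_2+\delta_3=0,\qquad\delta_1^3=\delta_2^3=\delta_3^3. \tag{2.1}$$
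For every $y\ne0$ there is such a triple with $\ell(y,\delta_i)<0$.

**The resolution.** We use the following facts from [W, Section 4]. Let $r$ be the radius function on the normal fibres $\mathbb C^2/G_j$, pulled back to the ALE spaces scaled by $t$ and truncated away from the singular set. Put $\varrho:=t+r$.

There is a model $\mathrm G_2$-structure $\tilde\phi_t$. It equals $\phi_0$ away from the singular set. Near $S_j$ it is obtained from $\phi_0$ by replacing the Kähler forms of $\mathbb C^2$ by closed forms $\tilde\omega_{t,l}$, which are the scaled Kähler forms of $X_j$ for small $r$. For $r\ge t$ we have $\nabla^k(\tilde\phi_t-\phi_0)=O(t^4r^{-4-k})$.

All norms, Hodge stars and adjoints on $Y$ refer to the metric of $\tilde\phi_t$. The norm $C^{k,\alpha}_\beta$ is the sum of the quantities $\sup\varrho^{j-\beta}|\nabla^jf|$, $j\le k$, and the correspondingly weighted Hölder seminorms. Then
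$$\|\psi_t-*\tilde\phi_t\|_{C^{0,\alpha}_0}\le ct^{1/2}. \tag{2.2}$$
Here and below $c$ is independent of $t$.

Restricting a class to the neighbourhoods $(T^3\times X_j)/H_j$ gives its *twisted part*
$$\kappa_{\rm tw}\in\mathcal H:=\bigoplus_j\big(H^2(T^3,\mathbb R)\otimes H^2(X_j,\mathbb R)\big)^{H_j}.$$
The map $\kappa\mapsto(\kappa_0,\kappa_{\rm tw})$ is an isomorphism, and the kernel of $\kappa\mapsto\kappa_{\rm tw}$ is $\varpi^*H^4(Y_0)$; see [J2, Chapter 12]. Likewise $b_1(Y)=b_1(Y_0)$.

**Tautological bundles.** For every unitary representation $\rho$ of $G_j$ there is a bundle $\mathcal R_\rho\to X_j$ with an ASD connection, depending additively on $\rho$. It approaches the flat connection defined by $\rho$ at rate $-3$, and it is infinitesimally rigid. The classes $c_1(\mathcal R_\rho)$, for $\rho$ irreducible and non-trivial, form a basis of $H^2(X_j,\mathbb R)$. See [KN, Lemma 7.1 and Appendix A] and [W, Section 5].

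We have $\mathcal R_\rho=(\mathcal R\otimes\rho)^{G_j}$, where $\mathcal R$ is asymptotic to the push-forward of the trivial line bundle under $\mathbb C^2\setminus0\to(\mathbb C^2\setminus0)/G_j$. Let $\Pi_j\subset\Pi$ be the stabiliser of an affine $3$-plane covering $S_j$. It acts on $\mathbb C^2$, and hence on this push-forward.

**Definition 2.1.** The resolution is *McKay equivariant* if, for each $j$, this action of $\Pi_j$ extends to an action on $\mathcal R$ which covers the action on $X_j$ and preserves the connection.

In that case $H_j$ permutes the classes $c_1(\mathcal R_\rho)$ as it permutes the representations $\rho$.

**The linearised operator.** For a connection $A$ and a closed $4$-form $\psi$, put
$$L_A(\xi,a):=\big(d_A^*a,\ d_A\xi+*(\psi\wedge d_Aa)\big).$$
This operator is formally self-adjoint. We need the following vanishing results.

**Proposition 2.2** ([W, Sections 7 and 8]). *Let $\beta\in(-3,0)$. A solution of $L_A\underline a=0$ vanishes in each of the following cases.*

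1. *$A$ is the pullback to $\mathbb R^3\times X_j$ of an infinitesimally rigid finite energy ASD instanton, and $\underline a\in C^{1,\alpha}_\beta$ for the weight $1+r$.*
2. *$A$ is flat on $\mathbb R^3\times(\mathbb C^2\setminus0)/G_j$, and $|\underline a|\le cr^\beta$.*

## 3 Constant curvature instantons on the orbifold

We use two kinds of building block.

A *regular summand* is a Hermitian line bundle $F\to T^7$ with a connection of curvature $-2\pi i\omega$, where the *slope* $\omega\in\mathfrak g^\circ$ is integral.

To define the second kind, let $P\subset\mathbb R^7$ be the direction of an affine $3$-plane covering some $S_j$. It is associative. Let $\Gamma_P\subset\mathrm{SU}(2)$ be the subgroup of $\Gamma$ acting trivially on $P$, and let $\Pi_P\subset\Pi$ be its preimage. For $u\in P$ put
$$\omega_u:=3\,i_u\mathrm{vol}_P-i_u\phi_0\in\mathfrak g .$$
These forms are fixed by $\Gamma_P$ and form a rational subspace. We call $u$ *generic* if
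$$\ell(u-\gamma u,\ \omega_u-\gamma\omega_u)\ne0\qquad\text{for all }\gamma\in\Gamma\setminus\Gamma_P. \tag{3.1}$$
By Lemma A.1, generic vectors form a dense open set.

A *twisted summand* is a $\Gamma_P$-equivariant bundle $F=\mathcal L\otimes\sigma$ on $T^7$, where:

* $\mathcal L$ is an equivariant line bundle with curvature $-2\pi i\omega_u$, for a generic $u$, on whose fibres all isotropy groups act trivially;
* $\sigma$ is an irreducible unitary representation of $\Pi_P$ with finite image, whose character is non-zero at some torsion element $g\neq 1$.

Its slope is $\omega_u$. Such an $\mathcal L$ exists for all sufficiently divisible multiples of a rational $\omega_u$: tensor together the $\Gamma_P$-translates of one line bundle and take the $|\Gamma|$-th power.

**Definition 3.1.** A *configuration* consists of regular summands with slopes $\omega_1,\dots,\omega_m$ and at most one twisted summand, with slope $\omega_0$. We require that the slopes lie in distinct $\Gamma$-orbits, and that $(\omega-\omega')^3\neq0$ for all distinct $\omega,\omega'$ in the union $\Omega$ of these orbits.

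Translating the summands by $\Gamma$ gives a $\Gamma$-equivariant bundle $\bigoplus_{\omega\in\Omega}F_\omega$. This is a bundle $E_0$ over $Y_0$, with a $\mathrm G_2$-instanton $A_0$.

Let $W$ be the space of $\Gamma$-equivariant maps $w\colon\Omega\to\mathbb R^7$. It is $(\mathbb R^7)^m$, or $(\mathbb R^7)^m\oplus P$ if there is a twisted summand. Put $d:=\dim W$. Let $a_w$ be the parallel $1$-form acting on $F_\omega$ as $\pm2\pi i\,w_\omega$, with a universal sign fixed below. Each $A_w:=A_0+a_w$ is a $\mathrm G_2$-instanton, and we write $L_w:=L_{A_w}$. Let $\mathfrak t$ be the space of imaginary scalars on each orbit of summands.

An *edge* $e$ is a $\Gamma$-orbit of unordered pairs $\{\omega,\omega'\}$ of distinct elements of $\Omega$. It is a *cross edge* if $\omega$ and $\omega'$ lie in different orbits. Put
$$\ell_e(w):=\ell(w_\omega-w_{\omega'},\ \omega-\omega'),$$
and let $\mu_e$ be the divisibility of $(\omega-\omega')^3/6$ in $H^6(T^7,\mathbb Z)$. Let $N$ be the order of the image of $\sigma$, or $N=1$ if there is no twisted summand.

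The operator $L_w$ splits into a diagonal block and one block for each edge.

**Proposition 3.2.**

1. *The kernel of the diagonal block is $\mathfrak t\oplus\{a_{w'}:w'\in W\}$.*
2. *For each edge $e$ there is a non-empty set $C_e\subset\mathbb R/\mathbb Z$, contained in a coset of $\frac1N\mathbb Z$, such that the block of $e$ is invertible unless $\ell_e(w)/\mu_e\in C_e$.*
3. *Let $e$ be a cross edge and let $c_e\in\mathbb R$ represent an element of $C_e$. There is a smooth family $V_e(w)$ of spaces of coclosed $1$-forms, of real dimension at least $2\mu_e$, on which $L_w$ acts by*
$$\lambda_e(w):=\nu_e\big(\ell_e(w)/\mu_e-c_e\big),\qquad\nu_e>0 .$$
*When $\lambda_e(w)=0$, the space $V_e(w)$ is the kernel of the block.*

*Proof.* (1) The diagonal block is flat, so its kernel consists of parallel invariant sections. The claim is clear for regular summands. For the twisted summand, by Schur's lemma, we must show that $(P^\perp\otimes\operatorname{End}\sigma)^{\Pi_P}=0$.

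By Clifford theory, $\sigma$ is induced from an irreducible representation $\sigma'$ of a subgroup $\Pi'\supset\mathbb Z^7$, on which $\mathbb Z^7$ acts by scalars. The space in question is $(P^\perp\otimes\operatorname{End}\sigma')^{G}$, where $G=\Pi'/\mathbb Z^7\subset\mathrm{SU}(2)$. The assumption on the character gives $G\ne1$. Finite subgroups of $\mathrm{SU}(2)$ have trivial Schur multiplier, so up to scalars $\sigma'$ is a linear representation of $G$. If $-1\in G$, it acts as $-1$ on $P^\perp\otimes\operatorname{End}\sigma'$. Otherwise $G$ is cyclic, $\sigma'$ has dimension one, and $G$ fixes no vector in $P^\perp$. In both cases there are no invariants.

(2) and (3). On $T^7$ the bundle $\operatorname{Hom}(F_{\omega'},F_\omega)$ is a sum of line bundles with curvature $-2\pi i\delta$, where $\delta=\omega-\omega'$. These differ by flat bundles of order dividing $N$. Consider one of them.

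Let $\delta^3/6$ be Poincaré dual to $\mu_ep$, with $p\in\mathbb Z^7$ primitive, and put $v=p/|p|$. The operator $L_w$ is the twisted Dirac operator on $\Lambda^0\oplus\Lambda^1$. Write
$$L_w=c(v)\nabla_v+L^\perp,$$
where $c$ denotes Clifford multiplication. Since $i_v\delta=0$, the two terms anticommute. So the kernel of $L_w$ lies in $\ker L^\perp$.

The operator $(L^\perp)^2$ is the sum of the transverse connection Laplacian, whose lowest eigenvalue is $2\pi\sum|\theta_i|$, and a curvature term with eigenvalues $2\pi(\pm\theta_1\pm\theta_2\pm\theta_3)$. Thus $\ker L^\perp$ is the lowest Landau level tensored with a single line of spinors. The curvature term kills $\Lambda^0$, because $\delta\in\mathfrak g$, so this line lies in $\Lambda^1$. On it $c(v)$ acts as $\pm i$. The sign is universal, since $v$ was oriented by $\delta^3$.

The flow lines of $v$ are circles of length $|p|$, all with the same holonomy. Hence, for the right choice of sign in $a_w$, the eigenvalues of $L_w$ on $\ker L^\perp$ are
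$$\frac{2\pi}{|p|}\big((w_\omega-w_{\omega'})(p)-c'\big),$$
with $c'$ running through a coset of $\mathbb Z$. Here $(w_\omega-w_{\omega'})(p)=\ell_e(w)/\mu_e$. Each eigenspace is the space of theta functions of a line bundle of class $\delta$ on the quotient $6$-torus, and has complex dimension $\mu_e$ [M, §16]. Its elements are coclosed, because $L_w$ preserves it.

Finally, for a cross edge the pair $\{\omega,\omega'\}$ has trivial stabiliser in $\Gamma$. So all of these sections occur on $Y_0$. ∎

**Definition 3.3.** A *cage* is a set $\mathcal E_1$ of cross edges, together with levels $c_e$ as in Proposition 3.2(3), such that:

1. $\Delta:=\{w:\lambda_e(w)\ge0\text{ for all }e\in\mathcal E_1\}$ is compact and has non-empty interior;
2. $\dim V_e>d$ for all $e\in\mathcal E_1$;
3. for $w\in\Delta$, the kernel of $L_w$ lies in $K_w:=\mathfrak t\oplus\{a_{w'}:w'\in W\}\oplus\bigoplus_{e\in\mathcal E_1}V_e(w)$.

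Condition (3) then also holds in a neighbourhood of $\Delta$.

## 4 Existence of cages

**Proposition 4.1.** *Let $\omega_*\in\mathfrak g^\circ$ and $\epsilon>0$. Optionally, fix $P$, $\sigma$ and a generic $u$ with $\omega_u$ rational. Then there are an $M\in\mathbb N$ and a sequence of configurations, indexed by integers $n\to\infty$, such that:*

* *each of them has a cage;*
* *they have the same number of regular summands;*
* *they have the same twisted summand, built from $\sigma$ and a positive multiple of $u$ (or none, if no such data were fixed);*
* *their sets $\Omega_{\rm reg}$ of regular slopes satisfy*
$$\Big|\frac1M\sum_{\omega\in\Omega_{\rm reg}}\Big(\frac\omega n\Big)^p-\sum_{\gamma\in\Gamma}(\gamma\omega_*)^p\Big|<\epsilon\qquad\text{for }p=1,2. \tag{4.1}$$

The proof has a geometric part, which makes $\Delta$ compact, and an arithmetic part, which keeps all other walls away from $\Delta$.

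### A rigid framework

Choose a compact, connected, $\Gamma$-invariant domain $D\subset\mathfrak g^\circ$ with smooth boundary and with $\omega_*$ in its interior. Choose $\epsilon_0>0$ such that $|\omega-\gamma\omega|\ge2\epsilon_0$ for all $\omega\in D$ and $\gamma\neq1$. A pair of points of $D$ is *short* if their distance is less than $\epsilon_0$. Short pairs give cross edges, and at most one between any two orbits.

A map $w$ from a subset of $D$ to $\mathbb R^7$ is *monotone* if $\ell(w_\omega-w_{\omega'},\omega-\omega')\ge0$ for all short pairs. A set $R$ *surrounds* $\omega$ if for every $y\ne0$ there is an $\omega'\in R$ with $\ell(y,\omega-\omega')<0$. By compactness of the unit sphere, a finite subset of $R$ then already surrounds $\omega$, and this is an open condition.

**Lemma 4.2.** *There is a finite set $R_1\subset D$ such that, on every finite $\Gamma$-invariant $R$ with $R_1\subset R\subset D$, the only equivariant monotone map is zero.*

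*Proof.* **Step 1. Reduction to maps defined on all of $D$.**

Each $\omega\in D$ is surrounded by interior points of $D$ arbitrarily close to it. Indeed, given $y\neq 0$, take a triple (2.1) with $\ell(y,\delta_i)<0$. Every closed half-space through the origin contains one of the $\delta_i$. After a small perturbation, $\omega-s\delta_i$ therefore lies in $\operatorname{int}D$ for small $s>0$.

By compactness there is a finite invariant set $R_0\subset\operatorname{int}D$ such that each $\omega\in D$ is surrounded by those points of $R_0$ which form a short pair with it. For a monotone map defined at $\omega$ and on $R_0$, this gives
$$|w_\omega|\le c(\omega)\max_{R_0}|w| .$$
If the lemma fails, then arbitrarily large finite invariant sets carry equivariant monotone maps with $\max_{R_0}|w|=1$. By Tychonoff's theorem there is then such a map on all of $D$. We show that it vanishes on $\operatorname{int}D$, which is a contradiction.

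**Step 2. The inequalities are equalities.**

Let $\omega\in\operatorname{int}D$ and let $\delta$ be small. Consider the triangle with vertices $\omega$, $\omega+\delta_1$, $\omega+\delta_1+\delta_2$. By (2.1) the three non-negative numbers attached to its sides add up to zero. Hence
$$\ell(w_{\omega+\delta}-w_\omega,\delta)=0 .$$
Seven such equations determine $w$ near any interior point by Cramer's rule, so $w$ is smooth. Its derivative $Q=dw_\omega$ satisfies $\ell(Q\delta,\delta)=0$ for all $\delta\in\mathfrak g$.

**Step 3. Solving the equalities.**

The maps $Q$ with this property form a $\mathrm G_2$-submodule of $\operatorname{Hom}(\mathfrak g,\mathbb R^7)=\mathbf 7\oplus\mathbf{27}\oplus\mathbf{64}$.

It does not contain $\mathbf{64}$. The highest weight vector of $\mathbf{64}$ is a product $\theta\otimes y$, for which $\ell(Q\delta,\delta)=\theta(\delta)\ell(y,\delta)$ is a non-zero polynomial.

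It does not contain $\mathbf{27}$. That summand is spanned by the maps $Q\delta=y\times i_y\delta$. If $\delta^3\ne0$ and $y$ lies in one of the eigenplanes of $\delta$, then $Q\delta$ is a non-zero vector in $\ker\delta$, so $\ell(Q\delta,\delta)\ne0$.

Therefore $dw_\omega(\delta)=i_{a(\omega)}\delta$ for a smooth map $a$ into $\mathbb R^7$. Symmetry of second derivatives gives $i_{da(\delta)}\delta'=i_{da(\delta')}\delta$. Evaluating on a non-zero $v\in\ker\delta$, and using $\mathfrak g\cdot v=v^\perp$, shows that $da(\delta)$ is parallel to $v$. So $da(\delta)=0$ whenever $\dim\ker\delta=3$. Such $\delta$ span $\mathfrak g$, and hence $a$ is constant.

Thus $w_\omega=b+i_a\omega$ on $\operatorname{int}D$, for constant vectors $a$ and $b$. By equivariance both are $\Gamma$-invariant, so both vanish by (A). ∎

The set $\operatorname{int}D$ also surrounds $0$. For if $\ell(y,\omega)\le0$ on $\operatorname{int}D$, then summing over $\Gamma$ and using (A) gives $\ell(y,\omega)=0$ there, and so $y=0$. We may therefore assume that $R_1$ contains points from distinct orbits which surround $0$.

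### Proof of Proposition 4.1

**Step 1. The set $\mathcal E_1$.**

Let $R$ be the union of the orbits of $R_1$ and of $M$ further orbits very close to that of $\omega_*$. For large $M$, (4.1) holds with $R$ in place of $\Omega_{\rm reg}/n$. Let $m$ be the number of orbits in $R$.

Let $\mathcal E_1$ consist of the short edges of $R$. If there is a twisted summand, add one edge from $\omega_0$ to each of the chosen points surrounding $0$. Then $\mathcal E_1$ contains at most one edge between any two orbits.

Evaluate the $\ell_e$ with regular slopes $R$ and with $\omega_0$ replaced by $0$. By Lemma 4.2 and the choice of the additional edges,
$$\ell_e(w)\ge0\ \text{ for all }e\in\mathcal E_1\quad\Longrightarrow\quad w=0. \tag{4.2}$$
This is an open condition on the slopes. Choose a ball $O\subset(\mathfrak g^\circ)^m$ about representatives of $R$, such that (4.2), the bound in (4.1) and distinctness of the orbits hold on $\overline O$.

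Fix the twisted summand with $\omega_0$ divisible by $d$. We will take $(\omega_1,\dots,\omega_m)\in nO$ integral and divisible by $d$. Then $\mu_e\ge d^3$, which gives condition (2) of Definition 3.3.

Let $\mathcal E_2$ consist of all remaining edges, except those joining the twisted orbit to itself. For the excepted edges, $\ell_e$ does not depend on the regular slopes, and it is non-zero by (3.1). Fix a ball $B\subset W$ whose closure misses their walls.

**Step 2. Independence.**

Regard each $\ell_e$ as a polynomial in $\omega_1,\dots,\omega_m$ with values in $W^*$. We claim that, for $e'\in\mathcal E_2$, no non-trivial linear combination of the $\ell_e$ with $e\in\mathcal E_1\cup\{e'\}$ is constant.

Consider an edge $\{\omega_i,\gamma\omega_j\}$ with $\omega_i$ regular and $j\neq i$. The part of $\ell_e$ which is cubic in $\omega_i$ and linear in $w_{\omega_j}$ is $-\ell(\gamma w_{\omega_j},\omega_i)$. Only edges between these two orbits contribute such terms. Two different such edges give non-proportional terms, since no element of $\mathrm G_2$ acts as $-1$ on $\mathbb R^7$ or on $P$. At most two edges of $\mathcal E_1\cup\{e'\}$ join the two orbits, so the coefficients of all cross edges vanish.

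If $e'$ joins a regular orbit to itself, then $\ell_{e'}$ is a homogeneous cubic, which is non-zero by Lemma A.1. This proves the claim.

**Step 3. Choice of the slopes.**

The components of $\delta\mapsto\delta^3$ have no common factor. A greatest common divisor would be a $\mathrm G_2$-invariant polynomial of degree at most three. The only non-constant candidate is $|\delta|^2$, and this does not divide $\theta_1\theta_2\theta_3$.

We use the following theorem of Ekedahl [E]; see [Po, Lemma 5.1]. If $f,g$ are coprime integer polynomials, then the upper density of lattice points at which $f$ and $g$ have a common prime factor larger than $q$ tends to $0$ as $q\to\infty$. For a fixed prime $p$, the density of points with $p^k\mid f$ also tends to $0$ as $k\to\infty$.

For $e\in\mathcal E_1$, the difference $\omega-\omega'$ is a surjective affine function of the regular slopes. It follows that the $\mu_e$, $e\in\mathcal E_1$, are bounded on a positive proportion of our lattice points in $nO$. So for infinitely many $n$ they take fixed values on a proportion bounded away from zero. Using these fixed values, put
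$$y_e:=\ell_e/\mu_e\quad(e\in\mathcal E_1),\qquad y_e:=\ell_e\quad(e\in\mathcal E_2).$$

Let $\mathcal E=\mathcal E_1\cup\mathcal E_2$. Let $I\subset\mathbb Z^{\mathcal E}$ be the group of those $k$ for which $\sum k_ey_e$ is a constant polynomial. A non-constant polynomial stays below a given bound only on a set of density zero. By a diagonal argument we can therefore choose slopes in $nO$, for a sequence $n\to\infty$, such that:

* they form a configuration with the given values of $\mu_e$, $e\in\mathcal E_1$;
* $\big|\sum k_ey_e\big|\to\infty$ in $W^*$ for every $k\notin I$;
* after division by $n$ they converge in $\overline O$.

Put $C_e':=C_e$ for $e\in\mathcal E_1$, and $C'_e:=\mu_eC_e$ for $e\in\mathcal E_2$. The walls of $e$ lie in $\{y_e\in C'_e\}$. Each $C'_e\subset\mathbb R/\mathbb Z$ has at most $N$ elements, so we may assume that it converges to a finite set $C_e^\infty$.

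**Step 4. Placing the cage.**

Push Lebesgue measure on $B$ forward under $(y_e)\colon W\to(\mathbb R/\mathbb Z)^{\mathcal E}$, and let $\nu$ be a weak limit along a subsequence. Its Fourier coefficients vanish outside $I$. So $\nu$ is invariant under translation by the subspace $\mathfrak s:=I^\perp\subset\mathbb R^{\mathcal E}$.

By Step 2, $\mathfrak s$ projects onto $\mathbb R^{\mathcal E_1\cup\{e'\}}$ for each $e'\in\mathcal E_2$. Hence the support of $\nu$ contains a point $y^*$ with $y^*_e\in C_e^\infty$ for $e\in\mathcal E_1$, and $y^*_e\notin C_e^\infty$ for $e\in\mathcal E_2$. It also contains $y^*+2\eta s$ for all $\eta$, where $s\in\mathfrak s$ has $s_e=1$ for all $e\in\mathcal E_1$.

Thus there is a $\vartheta>0$ with the following property. For every small $\eta>0$ and all large $n$ there are $w^n\in B$, and levels $c_e$ representing elements of $C_e$, with
$$\eta<y_e(w^n)-c_e<3\eta\quad(e\in\mathcal E_1),\qquad\operatorname{dist}(y_e(w^n),C'_e)>\vartheta\quad(e\in\mathcal E_2).$$

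The point $w^n$ is interior to $\Delta=\{y_e\ge c_e,\ e\in\mathcal E_1\}$. The functionals $n^{-3}\ell_e$ converge to a family satisfying (4.2). Hence $|w-w^n|\le c\eta n^{-3}$ on $\Delta$, with $c$ independent of $\eta$ and $n$. So $\Delta$ is compact, and every $y_e$ varies by at most $c'\eta$ on it.

Choose $\eta$ with $(c'+3)\eta<\min(\vartheta,1/N)$. For large $n$, the only walls meeting $\Delta$ are then the chosen ones. This is condition (3) of Definition 3.3. ∎

## 5 A persistence lemma

**Lemma 5.1.** *Let $\lambda_e$ be finitely many non-constant affine functions on $W=\mathbb R^d$ such that $\Delta=\{\lambda_e\ge0\text{ for all }e\}$ is compact with non-empty interior. Let $V=\bigoplus V_e$ be a Euclidean space with $\dim V_e>d$ for all $e$. Let $f_0$ be a smooth function on a neighbourhood $U$ of $\Delta\times\{0\}$ in $W\times V$, with*
$$f_0(w,x)=\tfrac12\sum_e\lambda_e(w)|x_e|^2+O(|x|^3).$$
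*Then every smooth function $f$ sufficiently close to $f_0$ in $C^2(U)$ has a critical point.*

*Proof.* Place the origin in the interior of $\Delta$, so that $k_e:=\lambda_e(0)>0$. The vector field $Z:=w\cdot\partial_w-\frac12x\cdot\partial_x$ satisfies
$$Zf_0=-\tfrac12\sum_ek_e|x_e|^2+O(|x|^3).$$
Put $\Delta_s:=(1+s)\Delta=\{\lambda_e\ge-sk_e\text{ for all }e\}$. Choose $s>0$, and then $\eta>0$, so small that the following hold on $\mathcal N:=\Delta_{2s}\times\{|x|\le\eta\}\subset U$:

* $Zf_0\le-c|x|^2$;
* wherever $\lambda_e\le-sk_e$, the Hessian of $f_0$ is negative definite on $V_e$.

Let $\chi$ be a smooth function which vanishes on $(-\infty,0]$ and has $\chi'>0$ on $(0,\infty)$. Put
$$h(w):=-\sum_e\chi(-\lambda_e(w)-sk_e).$$
Then $h$ vanishes on $\Delta_s$. Moreover $Zh\le0$ everywhere, and $Zh<0$ on $\partial\Delta_{2s}$.

Let $f$ be close to $f_0$, and let $f'$ be a Morse function close to $f+h$ in $C^2$. Then $Zf'<0$ on all of $\partial\mathcal N$. So there is a descending gradient-like vector field for $f'$ which equals $Z$ near $\partial\mathcal N$. It enters $\mathcal N$ transversally along $\{|x|=\eta\}$, and leaves transversally along $\mathcal N^-:=\partial\Delta_{2s}\times\{|x|\le\eta\}$. Thus $(\mathcal N,\mathcal N^-)$ is an index pair with $H_d(\mathcal N,\mathcal N^-)=\mathbb Z$. By the Morse inequalities [C], $f'$ has a critical point $(w,x)$ of index exactly $d$.

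If $w\notin\Delta_s$, the Hessian of $f'$ is negative definite on some $V_e$, so the index exceeds $d$. Hence $w\in\Delta_s$. Letting $f'\to f+h$, we obtain a critical point of $f+h$ with $w\in\Delta_s$. There $dh=0$, so it is a critical point of $f$. ∎

## 6 Deforming to genuine $\mathrm G_2$-instantons

Fix a configuration. Near a plane $\mathbb R^3$ covering $S_j$, use radial parallel transport to identify the lift of $E_0$ with the pullback of $E_0|_{\mathbb R^3}$. Then $A_0=A^{\parallel}+a^\perp$, where $A^\parallel$ is pulled back from $\mathbb R^3$ and $a^\perp$ is smooth and $O(r)$.

By (C), the bundle $(E_0|_{\mathbb R^3}\boxtimes\mathcal R)^{G_j}$ over $\mathbb R^3\times X_j$ descends to $(T^3\times X_j)/H_j$, and on the end it is identified with $E_0$. Patching gives a bundle $E\to Y$.

**Theorem 6.1.** *If the configuration has a cage, then $E$ carries a $\mathrm G_2$-instanton over $(Y,\phi_t)$ for all small $t$.*

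No non-degeneracy is assumed here. The proof occupies the rest of this section. We write $\|\cdot\|_1$ for the norm of $C^{1,\alpha}_{-1}$, and $\|\cdot\|_0$ for that of $C^{0,\alpha}_{-2}$. Since the singular set has codimension four, $\varrho^{-3}$ is uniformly integrable on $Y$ as $t\to0$.

Let $\chi_t$ be a standard cut-off function, equal to $0$ for $r\le t^{1/2}$ and to $1$ for $r\ge2t^{1/2}$. Let $a^{\mathcal R}=O(t^2r^{-3})$ be the difference between the connection of $\mathcal R$ and its flat limit. Define a connection $A_t$ on $E$ as follows:

* for $r\le t^{1/2}$, it is the product of $A^\parallel$ and the connection of $\mathcal R$;
* in the transition region, it is $A^\parallel+(1-\chi_t)a^{\mathcal R}+\chi_ta^\perp$;
* for $r\ge2t^{1/2}$, it is $A_0$.

For $w$ in a small compact convex neighbourhood of $\Delta$, put $A_{t,w}:=A_t+\chi_ta_w$. Let $L_{t,w}$ be the operator $L_{A_{t,w}}$ formed with $\psi_t$. The elements of $\mathfrak t$ define parallel sections for $A_{t,w}$. Let $K_{t,w}$ be the space obtained from $K_w$ by multiplying its $1$-form part by $\chi_t$.

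For a smooth $1$-form $y$ on $Y_0$ we have
$$\|F_{A_{t,w}}\wedge\psi_t\|_0\le ct^{1/2},\qquad\|L_{t,w}(\chi_ty)-\chi_tL_wy\|_0\le ct^{1/2}\|y\|_{C^2}. \tag{6.1}$$
Indeed, replacing $\psi_t$ by $*\tilde\phi_t$ costs $O(t^{1/2})$ by (2.2), because $\|F_{A_{t,w}}\|_0\le c$. For $r\le t^{1/2}$ the curvature of $\mathcal R$ then contributes nothing, and that of $A^\parallel$ is bounded. In the transition region all error terms are $O(r^{-1})$. Outside it they come from $\tilde\phi_t-\phi_0=O(t^2)$.

**Proposition 6.2.** *For small $t$ and every $\underline v\in C^{0,\alpha}$ there are unique $\underline a\perp K_{t,w}$ and $k\in K_{t,w}$ with $L_{t,w}\underline a-k=\underline v$. They satisfy $\|\underline a\|_1+|k|\le c\|\underline v\|_0$.*

*Proof.* The problem has index zero, so it suffices to prove the estimate. Pairing with $K_{t,w}$ and integrating by parts bounds $|k|$ by $c(\|\underline v\|_0+\sup\varrho|\underline a|)$. Schauder estimates on balls of radius comparable to $\varrho$ give the same bound for $\|\underline a\|_1$.

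If the estimate fails, there is therefore a sequence with $t\to0$, $w$ convergent, $\|\underline v\|_0\to0$, $\sup\varrho|\underline a|=1$, and $\|\underline a\|_1+|k|$ bounded. We argue as in [W, Section 8].

On the regular part of $Y_0$ a subsequence converges to a solution of $L_w\underline a=k\in K_w$ with $|\underline a|\le r^{-1}$. The equation holds across the singular set in the sense of distributions, so $\underline a$ is smooth. By uniform integrability, $\underline a\perp K_w$. The space $K_w$ is $L_w$-invariant and contains $\ker L_w$. Hence $k=0$ and $\underline a=0$.

So the points where $\varrho|\underline a|=1$ approach the singular set. Rescale at these points by $\varrho^{-1}$. The terms $k$, $A^\parallel$, $a^\perp$ and $a_w$ disappear in the limit. If $r/t$ stays bounded, we obtain a non-zero solution as in Proposition 2.2(1), with $\beta=-1$. If $r/t\to\infty$, we obtain one as in Proposition 2.2(2). Both are impossible. ∎

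Trivialise each bundle $V_e(w)$ isometrically, and put $V=\bigoplus_{e\in\mathcal E_1}V_e$. For small $x\in V$ we seek $(\xi,b)\perp K_{t,w}$ such that the connection $A:=A_{t,w}+\chi_tx+b$ satisfies
$$\big(d^*_{A_{t,w}}b,\ *(F_A\wedge\psi_t)+d_A\xi\big)\in K_{t,w}. \tag{6.2}$$
By (6.1), the term linear in $x$ lies in $K_{t,w}$ up to $O(t^{1/2}|x|)$. The non-linear terms are quadratic, and multiplication is bounded from $\|\cdot\|_1\times\|\cdot\|_1$ to $\|\cdot\|_0$.

Proposition 6.2 and the contraction principle therefore give a unique small solution, for $|x|$ below a bound independent of $t$. It satisfies
$$\|(\xi,b)\|_1\le c\big(t^{1/2}+|x|^2\big). \tag{6.3}$$
It is smooth by elliptic regularity. By the implicit function theorem it depends smoothly on $(w,x)$, with all derivatives bounded in $\|\cdot\|_1$ independently of $t$.

The Chern–Simons functional
$$CS_t(A_t+a):=\int_Y\big\langle a\wedge\big(F_{A_t}+\tfrac12d_{A_t}a+\tfrac16[a\wedge a]\big)\big\rangle\wedge\psi_t$$
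has gradient $*(F\wedge\psi_t)$. Define $f_t(w,x):=CS_t(A)$.

**Proposition 6.3.** *Every sequence $t\to0$ has a subsequence along which $f_t$ converges in $C^\infty$ to a function $f_0$ as in Lemma 5.1.*

*Proof.* The integrand of $CS_t$ is $O(\varrho^{-3})$ for $\|a\|_1$ bounded. So $CS_t$ is a cubic polynomial with uniformly bounded coefficients, and all derivatives of $f_t$ are bounded. This gives a convergent subsequence.

By (6.1) and (6.3), omitting $b$ changes $f_t$ by $O(t^{1/2}+|x|^3)$. By uniform integrability, $CS_t(A_{t,w}+\chi_tx)$ converges to the Chern–Simons functional of $A_w+x$ on $Y_0$. That functional vanishes at the instantons $A_w$, and so equals $\frac12\sum\lambda_e(w)|x_e|^2+O(|x|^3)$. ∎

**Proposition 6.4.** *If $t$ and $|x|$ are small and $(w,x)$ is a critical point of $f_t$, then $A$ is a $\mathrm G_2$-instanton.*

*Proof.* Throughout, $o(1)$ refers to $(t,x)\to0$, uniformly in $w$.

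First, $\|\xi\|_{L^2}\le c\|d_A\xi\|_{L^2}$ for all $\xi\perp\mathfrak t$. Otherwise there is a sequence with $(t,x)\to0$, $\|\xi\|_{L^2}=1$ and $\|d_A\xi\|_{L^2}\to0$. The Sobolev constant of $Y$ is uniformly bounded, because the metric is uniformly equivalent to a Ricci-flat metric with bounded diameter and with volume bounded below. By Kato's inequality, no $L^2$ mass is lost at the singular set. The limit is then a non-zero $A_w$-parallel section orthogonal to $\mathfrak t$, which is impossible.

By (6.2),
$$*(F_A\wedge\psi_t)=\chi_ty-d_A\xi$$
for a $1$-form $y=a_{\dot w}+\dot x\in K_w$. The Bianchi identity gives $d_A^*d_A\xi=d_A^*(\chi_ty)$. Since $y$ is coclosed for $A_w$, and $\varrho^{-1}$ is uniformly square integrable, (6.3) gives $\|d_A^*(\chi_ty)\|_{L^2}=o(1)|y|$. Hence $\|d_A\xi\|_{L^2}=o(1)|y|$.

Differentiate $A$ in the direction $(\dot w,\dot x)$. This gives $\dot A=\chi_ty+\dot b+O(|x||y|)$, with $\|\dot A\|_{L^2}\le c|y|$. Differentiating the condition $b\perp K_{t,w}$ shows that $\langle\chi_ty,\dot b\rangle=o(1)|y|^2$. Therefore
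$$0=df_t(\dot w,\dot x)=\langle\chi_ty-d_A\xi,\dot A\rangle=(1+o(1))\|y\|_{L^2}^2 .$$
So $y=0$, then $d_A\xi=0$, and finally $F_A\wedge\psi_t=0$. ∎

*Proof of Theorem 6.1.* Suppose that the conclusion fails along a sequence $t\to0$. Pass to a subsequence as in Proposition 6.3. Apply Lemma 5.1 on a neighbourhood of $\Delta\times\{0\}$ small enough for Proposition 6.4. This produces a $\mathrm G_2$-instanton on $E$ for all small $t$ in the subsequence, a contradiction. ∎

## 7 The cone of charges

### The charge of a configuration

**Lemma 7.1.** *We have $\kappa(E)_0=-\frac12\sum_{\omega\in\Omega}\operatorname{rk}(F_\omega)\,\omega^2+O(\operatorname{rk}E)$, with a constant depending only on the resolution.*

*Proof.* Represent $\beta\in H^3(Y_0)$ by a closed form which near each $S_j$ is a multiple of the volume form of $S_j$. Integrate it against the Chern–Weil form of $A_t$, and let $t\to0$. The region $r\ge2t^{1/2}$ gives the integral on the orbifold. In the remaining region only the curvature in the normal directions contributes. In the limit this gives $\int_{S_j}\beta$ times the charge of a tautological bundle of rank $\operatorname{rk}E$. ∎

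Each torsion element $g\in\Pi\setminus\{1\}$ is conjugate into exactly one $G_j$, and fixes an affine plane with some direction $P_g$. Let $\mathcal T$ be the space of $\Pi$-equivariant assignments $g\mapsto\tau(g)\in\Lambda^2P_g\otimes\mathbb C$.

For $\tau\in\mathcal T$ and $B\in(\Lambda^2)^\Gamma$, define $[\tau,B]\in\mathcal H\otimes\mathbb C$ to have $j$-th component
$$\sum_{\rho\ne1}\beta_\rho\cup c_1(\mathcal R_\rho),\qquad\beta_\rho:=\frac1{|G_j|}\Big(\dim\rho\cdot B|_{T^3}+\sum_{g\in G_j\setminus1}\overline{\chi_\rho(g)}\,\tau(g)\Big).$$
The first sum is over the non-trivial irreducible representations of $G_j$.

The map $\tau\mapsto[\tau,0]$ is onto. Indeed, given the $\beta_\rho$ for $\rho\ne1$, choose $\beta_1$ so that $\sum\dim\rho\cdot\beta_\rho=0$, and put $\tau(g)=\sum\chi_\rho(g)\beta_\rho$. This is equivariant by (C).

Over $T^3\times X_j$ we have $E=\bigoplus_\rho\operatorname{Hom}_{G_j}(\rho,E_0)\boxtimes\mathcal R_\rho$. Hence
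$$\kappa(E)_{\rm tw}=-[\tau_E,c_1(E_0)],\qquad\tau_E(g)=\sum_{\omega\in\Omega,\ g\omega=\omega}\operatorname{tr}(g|F_\omega)\,\omega|_{P_g}. \tag{7.1}$$
Regular summands contribute nothing to $\tau_E$. A twisted summand contributes
$$\tau_{\sigma,u}(g)=\sum_{\gamma\in\Pi/\Pi_P,\ \gamma P=P_g}\chi_\sigma(\gamma^{-1}g\gamma)\,(\gamma\omega_u)|_{P_g},$$
which is linear in $u$.

**Lemma 7.2.** *The $\tau_{\sigma,u}$, with $u$ generic and $\omega_u$ rational, span $\mathcal T$.*

*Proof.* Fix a torsion element $g_0\neq1$, and let $P=P_{g_0}$. The group $\Pi_P$ has finitely many conjugacy classes of torsion elements. They remain distinct in a suitable finite quotient, since virtually abelian groups are conjugacy separable. So some linear combination of the characters $\chi_\sigma$ equals $1$ on the class of $g_0$ and $0$ on all other non-trivial torsion classes. Characters vanishing on all these classes may be omitted.

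The forms $\omega_u|_P=2i_u\mathrm{vol}_P$ span $\Lambda^2P$. We thus obtain every element of $\mathcal T$ supported on the $\Pi$-conjugacy class of $g_0$. ∎

### Proof of Theorem 1.1(1)

The squares of elements of $\mathfrak g$ span a $\mathrm G_2$-module containing $\Lambda^4_1\oplus\Lambda^4_{27}$. By (A), $\Lambda^4_7$ has no $\Gamma$-invariant vectors. So $\mathcal C$ spans $H^4(Y_0,\mathbb R)$, and has non-empty interior.

Let $\mathcal K\subset H^4(Y,\mathbb Q)$ be the set of classes having a positive multiple $\kappa(E)$, where $E$ carries a $\mathrm G_2$-instanton for all small $t$. Taking direct sums shows that $\mathcal K$ is closed under positive rational combinations. By Theorem 6.1, it contains the charges of all the configurations of Proposition 4.1.

**Step 1. $\varpi^*\mathcal C\subset\overline{\mathcal K}$.**

Apply Proposition 4.1 without a twisted summand, and let $n\to\infty$. By (7.1), the twisted part of $\kappa(E)/(Mn^2)$ tends to zero. By Lemma 7.1 and (4.1), its bulk part is eventually within $\epsilon$ of $-\frac12\sum_\gamma(\gamma\omega_*)^2$. Since $\epsilon>0$ and $\omega_*\in\mathfrak g^\circ$ are arbitrary, the claim follows.

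**Step 2. The twisted parts of $\mathcal K$ are dense in $\mathcal H$.**

Let $\mathcal S$ be their closure, which is a convex cone. For the configurations of Step 1, $\kappa(E)_{\rm tw}/(Mn)$ is within $O(\epsilon)$ of $-[0,\sum_\gamma\gamma\omega_*]$. Since $(\Lambda^2)^\Gamma\subset\mathfrak g$, it follows that $\mathcal S$ contains $[0,B]$ for every $B\in(\Lambda^2)^\Gamma$.

Now include a twisted summand. By (7.1), $\mathcal S$ contains $-[\tau_{\sigma,u},0]$. Replacing $u$ by $-u$, it also contains $[\tau_{\sigma,u},0]$. By Lemma 7.2, $\mathcal S=\mathcal H$.

**Step 3. Conclusion.**

By Step 2 there are finitely many $\kappa_i\in\mathcal K$ whose twisted parts contain $0$ in the interior of their convex hull. Let $\kappa\in\varpi^*(\operatorname{int}\mathcal C)$. Every class near $\kappa$ is the sum of a small non-negative combination of the $\kappa_i$ and an element of $\varpi^*\mathcal C$. So $\kappa$ lies in $\mathcal O:=\operatorname{int}\overline{\mathcal K}$.

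A compact set $K\subset\mathcal O$ lies in the cone generated by finitely many elements of $\mathcal K$. These are all realised for $t$ less than a common $T$. Every rational class in this cone is a non-negative rational combination of them, so a multiple of it is realised by a direct sum $E$. Finally, $E\oplus E^*$ is an $\mathrm{SU}(r)$-bundle with $c_2=2\kappa(E)$. ∎

### Proof of Theorem 1.1(2)

Call a constant $3$-form $\beta$ *taming* if $-\omega\wedge\omega\wedge\beta>0$ for all $\omega\in\mathfrak g\setminus0$. Taming forms form an open, convex, $\mathrm G_2$-invariant cone containing $\phi_0$. By duality it suffices to show that $\int_{Y_0}\kappa(E)_0\wedge\beta\ge0$ for every $\Gamma$-invariant taming $\beta$.

Near $S_j$ write $\mathbb R^7=P\oplus\mathbb C^2$. Invariance under $G_j$ gives $\beta=\beta^++\beta^-$, with
$$\beta^+\in\Lambda^3P\oplus(P\otimes\Lambda^+\mathbb C^2),\qquad\beta^-\in P\otimes\Lambda^-\mathbb C^2 .$$
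The form $\beta^+$ is the average of $\beta$ over the subgroup $\mathrm{SU}(2)\subset\mathrm G_2$ fixing $P$. So it is taming, and hence so is $\beta^++s\beta^-$ for all $s\in[0,1]$.

Let $\beta_t^+$ be obtained from $\beta^+$ by replacing the Kähler forms of $\mathbb C^2$ by the $\tilde\omega_{t,l}$. Choose $h_t(r)\in[0,1]$ which vanishes for $r\le t^{1/2}$, equals $1$ outside a fixed small neighbourhood of $S_j$, and satisfies $|rh_t'|\le c/|\log t|$. Define
$$\beta_t:=\beta_t^++d\big(\tfrac12h_t\,i_{r\partial_r}\beta^-\big)$$
near $S_j$, and $\beta_t:=\beta$ elsewhere.

This is a closed form on $Y$ with $[\beta_t]=\varpi^*\beta+O(t^2)$. In frames adapted to $\phi_t$ it is uniformly close to $\beta^++h_t\beta^-$. So for small $t$ it is taming for $\phi_t$ at every point. For a $\mathrm G_2$-instanton we then have $\operatorname{tr}(F\wedge F)\wedge\beta_t\ge0$. Integrating and letting $t\to0$ proves the claim. ∎

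### Proof of Corollary 1.2

The cone $\mathcal O$ is open and non-empty, and every instanton is a direct sum of irreducible ones. This gives the first statement.

Since $b_1(Y)=0$, we have $H^6(Y,\mathbb Q)=0$, and every harmonic $2$-form on $(Y,\phi_t)$ lies in $\Lambda^2_{14}$. So every line bundle carries a $\mathrm G_2$-instanton. The Chern characters of bundles carrying instantons therefore span $H^0\oplus H^2\oplus H^4=K^0(Y)\otimes\mathbb Q$. ∎

## 8 An example

Let $Y$ be Joyce's first manifold [J2, Section 12.2]. Here $\Gamma=\mathbb Z_2^3$ acts on the standard torus, and the singular set consists of twelve copies of $T^3$ with $G_j=\mathbb Z_2$ and $H_j=1$. The manifold $Y$ is simply connected, has holonomy $\mathrm G_2$, and has $b_4=43$. Assumptions (A), (B) and (C) hold for every choice of Eguchi–Hanson spaces.

Write $\psi_0=\sum_Ie_I$ as a sum of seven signed monomials, indexed by the lines $I$ of the Fano plane. The $e_I$ form a basis of $H^4(Y_0)$, and are dual to the coordinate associative tori.

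As a representation of $\Gamma$, $\mathfrak g$ is the sum of seven Cartan subalgebras with distinct characters, one for each point of the Fano plane. Let $I,J,K$ be the lines through such a point. If $\omega$ lies in the corresponding subalgebra and has eigenvalues $\theta_i$, then
$$-\tfrac12\omega^2=-\theta_2\theta_3\,e_I-\theta_3\theta_1\,e_J-\theta_1\theta_2\,e_K .$$
Hence $\mathcal C$ is the sum of the seven round cones
$$\{a\,e_I+b\,e_J+c\,e_K:\ ab+bc+ca\ge0,\ a+b+c\ge0\}.$$

This is strictly larger than the cone spanned by the associative tori: it contains $2e_I+2e_J-e_K$. Every rational class in its interior has a multiple which is the charge of a $\mathrm G_2$-instanton for all small $t$. So does every rational class in a $43$-dimensional open cone around it. By contrast, the charges in [W] are combinations of the classes of the singular tori, which involve only three of the $e_I$.

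## Appendix: A non-vanishing lemma

**Lemma A.1.** *Let $P\subset\mathbb R^7$ be associative, and let $\gamma\in\mathrm G_2$ act non-trivially on $P$. Then the polynomial*
$$u\mapsto(u-\gamma u)\wedge(\omega_u-\gamma\omega_u)^3$$
*on $P$ is not identically zero.*

Every $\gamma\ne1$ acts non-trivially on some associative plane. So the lemma also shows that $\ell(y-\gamma y,\omega-\gamma\omega)$ is a non-zero polynomial on $\mathbb R^7\times\mathfrak g$, as used in Section 4.

*Proof.* Put
$$z=u-\gamma u,\qquad s=i_z\phi_0,\qquad b=i_u\mathrm{vol}_P,\qquad b'=\gamma b .$$
Then $\delta:=\omega_u-\gamma\omega_u=3(b-b')-s$, and $b^2=b'^2=0$. We have the identities
$$z\wedge s^2=2|z|^2{*s},\qquad|s|^2=3|z|^2,\qquad\langle s,b-b'\rangle=|z|^2 .$$
They give
$$*(z\wedge\delta^3)=12|z|^4+54*(z\wedge s\wedge b\wedge b'). \tag{A.1}$$
Suppose that this vanishes identically.

Extend (A.1) complex bilinearly, and take $u$ null. Then $u\wedge b=0$ and $\gamma u\wedge b'=0$, so the last term vanishes. Thus the quadratic form $|z|^2$ vanishes on the null cone. Hence $|z|^2=q|u|^2$ for a constant $q$, and $q>0$ by hypothesis. If $C$ is the composition of $\gamma|_P$ with the orthogonal projection to $P$, this says that $C+C^T=2-q$.

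Let $e_1,e_2,e_3$ be an oriented orthonormal basis of $P$, and put $z_i=e_i-\gamma e_i$. The vectors $\hat z_i=z_i/\sqrt q$ are orthonormal, and
$$\phi_0(z_1,z_2,z_3)=1-\operatorname{tr}C+\operatorname{tr}C-1=0 .$$
Therefore the $\hat z_i$ and the vectors $n_i:=\hat z_j\times\hat z_k$, with $(i,j,k)$ cyclic, are orthonormal. Let $y$ complete them to an orthonormal basis. Then
$$i_{\hat z_1}\phi_0=\hat z_2\wedge n_3-\hat z_3\wedge n_2\pm n_1\wedge y .$$

The projection of $z_j\times z_k$ to $P$ is
$$e_i+Ce_i-(e_j\times Ce_k+Ce_j\times e_k)=(1+C+C^T-\operatorname{tr}C)\,e_i=\tfrac q2\,e_i .$$
So $\langle e_i,n_j\rangle=\frac12\delta_{ij}$.

Now take $u=e_1$. Then $b\wedge b'=e_2\wedge e_3\wedge z_2\wedge z_3$, and hence
$$*(z\wedge s\wedge b\wedge b')=\pm q^2\det\big(\langle e_i,n_j\rangle\big)_{i,j=2,3}=\pm\tfrac14q^2 .$$
Thus (A.1) equals $(12\pm\frac{27}2)q^2\ne0$, a contradiction. ∎
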